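\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Curvature Estimates in Manifolds\\ with a Lower Ricci Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
We show that a lower bound for the Ricci curvature gives an a-priori $L^p$-bound for the full Riemann tensor. It holds for all $p<1$ on noncollapsed balls, and for all $p<1/2$ without any assumption on the volume. The bound tends to zero as the curvature and volume bounds approach their Euclidean values.
\end{abstract}

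\section{Introduction}
Let $(M^n,g)$ be a complete Riemannian manifold with Riemann tensor $R$. Several comparison hypotheses are known to force an integral bound for $R$. If the sectional curvature is at least $-1$, then $R$ is bounded in $L^1$ on every unit ball~\cite{P}. If $|\Ric|\le n-1$ and the ball is noncollapsed, then $R$ is bounded in $L^p$ for $p<2$~\cite{CN}, and even in $L^2$~\cite{JN}. The question is what remains when only a lower bound for the Ricci curvature is given. Yau~\cite{Y} and Naber~\cite{N} proposed an $L^1$-bound for the scalar curvature; see \cite{CLL,X} for recent work on such integrals. The closest result to ours is due to Jiang and Naber (see \cite{JN,N}), who bounded the \emph{Ricci} tensor in $L^p$, $p<1$, on noncollapsed balls. To our knowledge, no a-priori bound for the Weyl tensor was known under these hypotheses, for any exponent $p>0$. Here we prove such a bound, and we also obtain one for collapsed balls.

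The obstacle is that Bochner's formula for a harmonic function contains only the Ricci tensor. Finster and Kath~\cite{FK} met the same obstacle when they extended the estimate of curvature by mass in~\cite{BF} to dimensions above three. Their remedy was to take enough harmonic spinors to span the fibre, and to combine them into an operator $P_x$. The trace of the squared curvature against $P_x$ controls all of $R$ wherever $P_x$ is close to the identity, and a first-order energy bounds the exceptional set where this fails.

We apply their idea to the gradients of $n$ harmonic functions. Two changes are needed. First, the $L^2$-estimate for second derivatives in~\cite{FK} involves $\sup|R|$ and $\nabla R$, which are not available. We use instead that the Laplacian of the Gram matrix of the gradients is bounded in $L^1$, so that its Hessian is bounded in weak $L^1$. This Hessian determines $R$ up to quadratic terms. Second, we cannot discard the exceptional set. We cover it by balls whose radii satisfy $\sum r_j^{n-2p}\le 1/2$ and repeat the argument in each ball. This kind of induction over scales also occurs in~\cite{P}.

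To state the results, let $B_r(x)$ denote the open geodesic ball and $\omega_n$ the volume of the Euclidean unit ball. We assume $n\ge2$ throughout.

\begin{Thm}\label{thm1}
Let $M^n$ be complete with $\Ric\ge-(n-1)$, and let $x\in M$.
\begin{itemize}
\item[(a)] If $0<p<1$ and $\vol B_1(x)\ge v>0$, then
\[ \int_{B_1(x)}|R|^p\,d\mu\;\le\;c(n,p,v)\,. \]
\item[(b)] If $0<p<1/2$, then, with no assumption on the volume,
\[ \int_{B_1(x)}|R|^p\,d\mu\;\le\;c(n,p)\,. \]
\end{itemize}
\end{Thm}

In~\cite{FK} the curvature becomes small with the mass. In our setting the defect in Bishop's volume inequality plays this role.

\begin{Thm}\label{thm2}
For $0<p<1$ and $\eta>0$ there is $\delta=\delta(n,p,\eta)>0$ with the following properties.
\begin{itemize}
\item[(a)] If $M^n$ is complete, $\Ric\ge-\delta$ and $\vol B_{10}(x)\ge(1-\delta)\,\omega_n10^n$, then $\int_{B_1(x)}|R|^p\,d\mu\le\eta$.
\item[(b)] If $M^n$ is closed, $\Ric\ge n-1$ and $\vol M\ge(1-\delta)\vol S^n$, then $\int_M|R-R_1|^p\,d\mu\le\eta$. Here $R_1$ is the tensor of constant curvature one formed from $g$.
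\end{itemize}
\end{Thm}

Thus a lower Ricci bound gives two-sided bounds $|R|\le\lambda$ outside a subset of $B_1(x)$ of volume at most $c\lambda^{-p}$. In the situation of Colding's volume sphere theorem~\cite{C1}, all sectional curvatures are close to one outside a set of small volume. By scaling, every complete manifold with $\Ric\ge0$ satisfies
\[ \sup_{x\in M,\;r>0}\; r^{2p-n}\int_{B_r(x)}|R|^p\,d\mu\;<\;\infty \]
for $p<1/2$, and for all $p<1$ if it has Euclidean volume growth.

Theorem~\ref{thm1}(a) fails for $p>1$, as one sees by rounding off the vertex of a two-dimensional cone and multiplying by $\R^{n-2}$. We do not decide the endpoint $p=1$, so the noncollapsed conjecture of Yau and Naber is not proved here. Theorem~\ref{thm1}(b) fails for $p=1$ when $n\ge3$ (Section~\ref{sec6}). We do not know whether it holds for $1/2\le p<1$.

\section{Ricci Limits, Harmonic Charts}
This section collects the results which we quote. We fix $p\in(0,1)$ and put
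\[ s\;=\;n-2p\;>\;n-2\,. \]
The integral of $|R|^p$ scales like the $s$-th power of length. The letter $C$ denotes constants which depend only on $n$ and $p$, and $\Delta=\operatorname{div}\operatorname{grad}$.

Let $(M_i,x_i)$ be complete $n$-manifolds with a common lower Ricci bound. A subsequence converges in the pointed Gromov--Hausdorff sense to a proper length space $(X,x)$. The following facts are due to Cheeger and Colding.
\begin{itemize}
\item[(F1)] If $\vol B_1(x_i)\to0$, then $X$ has Hausdorff dimension at most $n-1$ \cite[\S3]{CC2}.
\item[(F2)] If $\inf_i\vol B_1(x_i)>0$, then the volumes of balls converge to the Hausdorff measure $\mathcal H^n$ of the limit balls. Outside a set of Hausdorff dimension at most $n-2$, every $z\in X$ is regular; in particular $\mathcal H^n(B_r(z))/(\omega_nr^n)\to1$ as $r\to0$ \cite[\S\S5,6]{CC2}.
\item[(F3)] If $\Ric\ge-\delta_i$ with $\delta_i\to0$ and $\vol B_{10}(x_i)\to\omega_n10^n$, then $B_5(x)$ is isometric to a Euclidean ball \cite{C2,CC1,DG}.
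\end{itemize}

We also use three local results, valid when $\Ric\ge-1$ on $B_5(x)$. The first is the Bishop--Gromov inequality. The second is Buser's Poincar\'e inequality~\cite{Bu},
\begin{equation}\label{poinc}
\int_{B_r(y)}|f-f_{B_r(y)}|^2\,d\mu\;\le\;Cr^2\int_{B_r(y)}|\nabla f|^2\,d\mu\,,
\qquad y\in B_1(x),\quad r\le1\,,
\end{equation}
where $f_B$ is the mean value over $B$. The third is the existence of good cutoff functions \cite[Theorem~6.33]{CC1}: for $k=1,2,3$ there is a smooth $\varphi_k$ with values in $[0,1]$ such that
\begin{equation}\label{cut}
\varphi_k=1\ \text{on}\ B_k(x)\,,\qquad \operatorname{supp}\varphi_k\subset B_{k+1}(x)\,,\qquad |\nabla\varphi_k|+|\Delta\varphi_k|\le C\,.
\end{equation}

For a map $u=(u^1,\dots,u^n)$ we write $G$ for the Gram matrix,
\[ G^{ab}\;=\;\langle\nabla u^a,\nabla u^b\rangle\,. \]
The next definition is a form of the splitting maps of~\cite{CC1}. The constant $C_0=C_0(n)$ in it is fixed in the proof of Lemma~\ref{chart}.

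\begin{Def}
Let $0<\varepsilon\le1$. Suppose that $\Ric\ge-\varepsilon$ on $B_5(x)$ and that $\vol B_1(x)\ge\omega_n/2$. A harmonic map $u:B_4(x)\to\R^n$ is an \emph{$\varepsilon$-chart at $x$} if
\[ \sup_{B_4(x)}|\nabla u|\;\le\;C_0\,,\qquad \int_{B_4(x)}|G-\Id|\,d\mu\;\le\;\varepsilon\,. \]
\end{Def}
We do not require $du$ to be invertible. By the Bishop--Gromov inequality, the hypotheses of the definition imply
\begin{equation}\label{volb}
\vol B_4(x)\le C\,,\qquad \vol B_r(y)\ge r^n/C\quad\text{for } y\in B_1(x),\ r\le1\,.
\end{equation}

\begin{Lemma}\label{chart}
Let $(M_i,x_i)\to(X,x)$ be as above. Suppose that $B_5(x)$ is isometric to a Euclidean ball and that $\Ric\ge-\delta_i$ on $B_5(x_i)$ with $\delta_i\to0$. Then along a subsequence there are $\varepsilon_i$-charts at $x_i$ with $\varepsilon_i\to0$.
\end{Lemma}
\begin{proof}
By (F1) the sequence does not collapse, and by (F2) $\vol B_1(x_i)\to\omega_n$. The Euclidean coordinates are harmonic on $B_5(x)$. By the harmonic approximation theorem of~\cite{AH2}, along a subsequence they are strong $H^{1,2}$-limits on $B_{9/2}$ of harmonic functions $u_i^a$. Strong convergence implies that the Gram matrices converge to $\Id$ in $L^1$ on $B_4$~\cite{AH1}. The $L^2$-norms of the $u_i^a$ are eventually bounded by a dimensional constant. Hence the mean value inequality~\cite{LS} and the gradient estimate~\cite{CY} give $|\nabla u_i|\le C_0(n)$ on $B_4(x_i)$.
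\end{proof}

\section{The Weak-Type Argument}
In this section we estimate the second derivatives of the Gram matrix of an $\varepsilon$-chart $u$. Balls without a specified center are centered at $x$.

\begin{Lemma}\label{bochner}
$\displaystyle\int_{B_3}\big(|\nabla^2u|^2+|\Delta G|\big)\,d\mu\;\le\;C\varepsilon$.
\end{Lemma}
\begin{proof}
The form $Q=\Ric+\varepsilon g$ is nonnegative on $B_4$. Bochner's formula reads
\begin{equation}\label{boch}
\tfrac12\Delta G^{ab}+\varepsilon\,G^{ab}\;=\;\langle\nabla^2u^a,\nabla^2u^b\rangle+Q(\nabla u^a,\nabla u^b)\,.
\end{equation}
The right side is a positive semi-definite matrix. Let $q$ be its trace. Multiplying the trace of (\ref{boch}) by $\varphi_3$ and integrating by parts, we get
\[ \int_{B_3}q\,d\mu\;\le\;\frac12\int(\Tr G-n)\,\Delta\varphi_3\,d\mu+\varepsilon\int\varphi_3\Tr G\,d\mu\;\le\;C\varepsilon\,. \]
Now $|\nabla^2u|^2\le q$. Each entry of a positive semi-definite matrix is bounded by its trace, so also $|\Delta G^{ab}|\le2q+C\varepsilon$.
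\end{proof}

To pass from the Laplacian to the Hessian, we need a Calder\'on--Zygmund inequality whose constant depends only on the lower Ricci bound. Inequalities of this kind were obtained in~\cite{CCT} by heat kernel methods. We include a proof of the local version needed here. It uses a known device, the replacement of the Calder\'on--Zygmund decomposition by an obstacle problem, together with the $L^1$-estimate of Brezis and Strauss~\cite{BS}.

\begin{Lemma}\label{cz}
Suppose that $\Ric\ge-1$ on $B_3$. Then for all $F\in C_c^\infty(B_3)$ and $\lambda>0$,
\[ \vol\{y\in B_1:\ |\nabla^2F|>\lambda\}\;\le\;\frac C\lambda\,\|F-\Delta F\|_1\,. \]
\end{Lemma}
\begin{proof}
Put $f=F-\Delta F$. Let $w\in H^1_0(B_3)$ be the minimizer of the convex and coercive functional
\[ w\;\longmapsto\;\int_{B_3}\Big(\tfrac12|\nabla w|^2+\tfrac12w^2-fw+\lambda|w|\Big)\,d\mu\,, \]
and define
\[ \ell(\xi)\;=\;\int_{B_3}\big(f\xi-w\xi-\langle\nabla w,\nabla\xi\rangle\big)\,d\mu\,,\qquad \xi\in H_0^1(B_3)\,. \]
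Comparison with $w+t\xi$ gives $|\ell(\xi)|\le\lambda\|\xi\|_1$. Comparison with $(1+t)w$ gives $\ell(w)=\lambda\|w\|_1$. Hence $\ell$ is represented by a function $\nu$, and
\[ w-\Delta w=f-\nu\,,\qquad |\nu|\le\lambda\,,\qquad \nu=\lambda\operatorname{sign}w\ \text{ a.e.\ on }\{w\ne0\}\,. \]
By elliptic regularity, $w\in W^{2,2}_{\rm loc}$. Therefore $\nabla w$ and $\nabla^2w$ vanish almost everywhere on $\{w=0\}$, and $\nu=f$ almost everywhere on this set.

Choose $\xi=\max(-1,\min(1,w/t))$ with $t>0$. Then $w\xi\ge0$ and $\langle\nabla w,\nabla\xi\rangle\ge0$, so that $\int\nu\xi\,d\mu\le\|f\|_1$. Letting $t\to0$, we obtain
\begin{equation}\label{cz1}
\lambda\,\vol\{w\ne0\}\;\le\;\|f\|_1\,.
\end{equation}
It follows that $\|\nu\|_1\le2\|f\|_1$, and thus
\begin{equation}\label{cz2}
\|\nu\|_2^2\;\le\;2\lambda\|f\|_1\,.
\end{equation}

The function $V=F-w\in H^1_0(B_3)$ solves $V-\Delta V=\nu$. Testing with $V$ gives $\|V\|_2^2+\|\nabla V\|_2^2\le\|\nu\|_2^2$, and hence $\|\Delta V\|_2\le2\|\nu\|_2$. Let $\zeta$ be a Lipschitz cutoff function which equals one on $B_1$, is supported in $B_2$, and has $|\nabla\zeta|\le2$. The integrated Bochner formula is
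\begin{align*}
\int\zeta^2|\nabla^2V|^2\,d\mu\;=\;\int\Big(&\zeta^2(\Delta V)^2-\zeta^2\Ric(\nabla V,\nabla V)\\
&+2\zeta\,\Delta V\,\langle\nabla\zeta,\nabla V\rangle-2\zeta\,\nabla^2V(\nabla\zeta,\nabla V)\Big)\,d\mu\,.
\end{align*}
It extends from smooth functions to $W^{2,2}_{\rm loc}$ by approximation. Absorbing the last term into the left side and using (\ref{cz2}), we find
\[ \int_{B_1}|\nabla^2V|^2\,d\mu\;\le\;C\|\nu\|_2^2\;\le\;C\lambda\|f\|_1\,. \]
Since $\nabla^2F=\nabla^2V$ almost everywhere on $\{w=0\}$, the claim follows from Chebyshev's inequality and (\ref{cz1}).
\end{proof}

\begin{Corollary}\label{weak}
For an $\varepsilon$-chart and every $\lambda>0$,
\[ \vol\{y\in B_1:\ |\nabla^2G|+|\nabla^2u|^2>\lambda\}\;\le\;\frac{C\sqrt\varepsilon}{\lambda}\,. \]
\end{Corollary}
\begin{proof}
Apply Lemma~\ref{cz} to $F=\varphi_1\,(G^{ab}-\delta^{ab})$. We have $|\nabla G|\le C|\nabla^2u|$. Hence (\ref{cut}), Lemma~\ref{bochner} and the Schwarz inequality give
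\[ \|F-\Delta F\|_1\;\le\;C\int_{B_2}\big(|G-\Id|+|\nabla G|+|\Delta G|\big)\,d\mu\;\le\;C\sqrt\varepsilon\,. \]
The term $|\nabla^2u|^2$ is bounded in $L^1$ by Lemma~\ref{bochner}.
\end{proof}

\section{A-Priori Estimates for the Gram Operator}
In analogy with the spinor operator of~\cite{FK}, we associate to an $\varepsilon$-chart the \emph{Gram operator}
\[ P_y\,:\;T_yM\longrightarrow T_yM\,,\qquad P_yX\;=\;\sum_{a=1}^n\langle\nabla u^a,X\rangle\,\nabla u^a\,. \]
Since $P_y=du^*du$ and $G(y)=du\,du^*$, the two have the same eigenvalues. The next lemma bounds the set where $P_y$ is far from the identity. A bound for its volume would not suffice for the iteration in Section~\ref{sec5}; we need its $s$-dimensional Hausdorff content. The proof is the telescoping argument familiar from Cheeger--Colding theory.

\begin{Lemma}\label{gram}
There is $\varepsilon_0=\varepsilon_0(n,p)>0$ with the following property. For every $\varepsilon$-chart at $x$ with $\varepsilon\le\varepsilon_0$ there are countably many balls $B_{r_j}(y_j)$, with $y_j\in B_1(x)$ and $r_j\le1/2$, such that
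\begin{equation}\label{content}
\sum_jr_j^s\;\le\;C\sqrt\varepsilon\;\le\;\frac12
\end{equation}
and
\begin{equation}\label{pinch}
\tfrac12\,\Id\;\le\;P_y\;\le\;\tfrac32\,\Id\qquad\text{for all } y\in B_1(x)\setminus D\,,\quad D=\bigcup_jB_{r_j}(y_j)\,.
\end{equation}
\end{Lemma}
\begin{proof}
Call $y\in B_1(x)$ exceptional if there is $\rho\le1/10$ with
\[ \int_{B_\rho(y)}|\nabla^2u|^2\,d\mu\;>\;\sqrt\varepsilon\;\rho^s\,. \]
By Vitali's lemma we can select disjoint balls $B_{\rho_j}(y_j)$ of this kind such that the balls of radii $r_j=5\rho_j$ cover all exceptional points. Lemma~\ref{bochner} then gives
\[ \sum_jr_j^s\;\le\;\frac{5^s}{\sqrt\varepsilon}\int_{B_2(x)}|\nabla^2u|^2\,d\mu\;\le\;C\sqrt\varepsilon\,. \]

Suppose that $y$ is not exceptional. For $\rho\le1/10$, the inequalities (\ref{poinc}), (\ref{volb}) and $|\nabla G|\le C|\nabla^2u|$ yield
\[ \big|G_{B_{\rho/2}(y)}-G_{B_\rho(y)}\big|\;\le\;C\rho\,\big(\sqrt\varepsilon\,\rho^{s-n}\big)^{1/2}\;=\;C\varepsilon^{1/4}\rho^{1-p}\,. \]
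Because $p<1$, these bounds can be summed over $\rho=2^{-k}/10$, $k\ge0$. The mean value of $G$ over $B_{1/10}(y)$ differs from $\Id$ by at most $C\varepsilon$. As $G$ is continuous, we conclude that $|G(y)-\Id|\le C\varepsilon^{1/4}$. It remains to choose $\varepsilon_0$ small.
\end{proof}

\section{Proof of the Curvature Estimates}\label{sec5}
We first recover the Riemann tensor from the Gram matrix at the points where $P_y$ is invertible.

\begin{Lemma}\label{point}
At every point where $\frac12\Id\le P_y\le\frac32\Id$,
\[ |R|\;\le\;C\big(|\nabla^2G|+|\nabla^2u|^2\big)\,. \]
\end{Lemma}
\begin{proof}
Let $e_1,\dots,e_n$ be an orthonormal basis of $T_yM$. The endomorphisms $R(e_\alpha,e_\beta)$ are skew, so their negative squares are positive semi-definite. As in \cite[\S5]{FK}, we take the trace against $P_y$ and apply the Ricci identity:
\begin{align}
\tfrac12|R|^2\;&\le\;-\sum_{\alpha,\beta}\Tr\big(R(e_\alpha,e_\beta)^2P_y\big)\nonumber\\
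&=\;\sum_{a,\alpha,\beta}|R(e_\alpha,e_\beta)\nabla u^a|^2\;\le\;4\,|\nabla^3u|^2\,.\label{trace}
\end{align}
Next, for any vector $X$,
\[ \langle\nabla G^{ab},X\rangle\;=\;\nabla^2u^a(X,\nabla u^b)+\nabla^2u^b(X,\nabla u^a)\,. \]
Permuting the indices and using the symmetry of the Hessian, we obtain
\[ 2\,\nabla^2u^a(\nabla u^b,\nabla u^c)\;=\;\langle\nabla G^{ac},\nabla u^b\rangle+\langle\nabla G^{ab},\nabla u^c\rangle-\langle\nabla G^{bc},\nabla u^a\rangle\,. \]
We differentiate this identity in the direction of a unit vector $X$. Since $|\nabla G|\le2|\nabla u|\,|\nabla^2u|$, the result is
\[ \big|(\nabla_X\nabla^2u^a)(\nabla u^b,\nabla u^c)\big|\;\le\;C\,|\nabla u|\,\big(|\nabla^2G|+|\nabla^2u|^2\big)\,. \]
By assumption, the vectors $\nabla u^b$ form a basis of $T_yM$ whose Gram matrix has eigenvalues in $[1/2,3/2]$. Hence $|\nabla^3u|\le C(|\nabla^2G|+|\nabla^2u|^2)$, and (\ref{trace}) gives the result.
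\end{proof}

\begin{Corollary}\label{off}
In the situation of Lemma~\ref{gram},
\[ \int_{B_1(x)\setminus D}|R|^p\,d\mu\;\le\;C\varepsilon^{p/2}\,. \]
\end{Corollary}
\begin{proof}
By (\ref{pinch}), Lemma~\ref{point}, Corollary~\ref{weak} and (\ref{volb}), the integral is at most
\[ C\int_0^\infty\lambda^{p-1}\min\big(1,\sqrt\varepsilon/\lambda\big)\,d\lambda\;=\;\frac{C\varepsilon^{p/2}}{p(1-p)}\,.\qedhere \]
\end{proof}

We now remove the exceptional set. Let us call a ball $B_r(y)$ \emph{$K$-reducible} if there are at most countably many balls $B_{r_j}(y_j)$, with $y_j\in B_r(y)$ and $r_j\le r/2$, such that
\[ \sum_jr_j^s\;\le\;\frac{r^s}2\,,\qquad \int_{B_r(y)\setminus\bigcup_jB_{r_j}(y_j)}|R|^p\,d\mu\;\le\;Kr^s\,. \]
This property is invariant under scaling of the metric.

\begin{Lemma}\label{absorb}
Suppose that all balls $B_r(y)$ with $d(y,y_0)+2r\le2r_0$ are $K$-reducible. Then
\[ \int_{B_{r_0}(y_0)}|R|^p\,d\mu\;\le\;2Kr_0^s\,. \]
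\end{Lemma}
\begin{proof}
Let $A$ be the supremum of $r^{-s}\int_{B_r(y)}|R|^p\,d\mu$ over this family of balls. It is finite, because $s<n$ and the metric is smooth on the compact closure of $B_{2r_0}(y_0)$. If $B_r(y)$ belongs to the family, then so do the balls $B_{r_j}(y_j)$, since
\[ d(y_j,y_0)+2r_j\;\le\;d(y,y_0)+2r\,. \]
Therefore $A\le K+A/2$.
\end{proof}

Let $M$ be complete with $\Ric\ge-(n-1)$. We call $B_r(y)$ \emph{$\delta$-regular} if $r\le\delta$ and
\[ \vol B_t(z)\;\ge\;(1-\delta)\,\omega_nt^n\qquad\text{for all } z\in B_{2r}(y),\ t\le10r\,. \]

\begin{Lemma}\label{reg}
There is $\delta_0=\delta_0(n,p)>0$ such that every $\delta_0$-regular ball satisfies
\[ \int_{B_r(y)}|R|^p\,d\mu\;\le\;Cr^s\,. \]
\end{Lemma}
\begin{proof}
Rescale a $\delta$-regular ball to radius one. Then $\Ric\ge-(n-1)\delta^2$ and $\vol B_{10}(y)\ge(1-\delta)\,\omega_n10^n$. For some $\delta_0>0$, every such ball with $\delta=\delta_0$ has an $\varepsilon_0$-chart at its center. Indeed, a sequence of counterexamples with $\delta\to0$ would contradict (F3) and Lemma~\ref{chart}. By Lemma~\ref{gram} and Corollary~\ref{off}, every $\delta_0$-regular ball is therefore $C$-reducible.

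If $B_{r_0}(y_0)$ is $\delta_0$-regular, then so is every $B_r(y)$ with $d(y,y_0)+2r\le2r_0$. Thus Lemma~\ref{absorb} applies.
\end{proof}

The main theorem follows by covering a limit space with regular balls and a set of small content.

\begin{proof}[Proof of Theorem~\ref{thm1}]
We claim that there is a constant $K$ such that every ball $B_1(x)$ satisfying the hypotheses of the theorem is $K$-reducible. It may depend on $n,p,v$ in case~(a), and on $n,p$ in case~(b).

Suppose not. Then there are $(M_i,x_i)$ satisfying the hypotheses such that $B_1(x_i)$ is not $i$-reducible. After passing to a subsequence, they converge to a limit $(X,x)$, and $\vol B_1(x_i)$ converges as well. We define $Z\subset X$ as follows.
\begin{itemize}
\item If the limit of the volumes is positive, $Z$ is the set of points which are not regular. By (F2), $\dim Z\le n-2<s$.
\item If the limit is zero, $Z=X$. This occurs only in case~(b). By (F1) and $p<1/2$, we have $\dim Z\le n-1<s$.
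\end{itemize}
In both cases $\mathcal H^s(Z)=0$. Let $Y$ be the closed unit ball about $x$. We can cover $Z\cap Y$ by countably many open balls $B_{\rho_j}(z_j)$ with
\begin{equation}\label{cover}
z_j\in Y\,,\qquad 3\rho_j\le\tfrac12\,,\qquad \sum_j(3\rho_j)^s\le\tfrac12\,.
\end{equation}

Now let $z\in Y\setminus Z$. We show that there is $\rho_z>0$ such that, whenever $z_i\to z$, the ball $B_{3\rho_z}(z_i)$ is $\delta_0$-regular for large $i$. Choose $t_0>0$ so small that
\[ \mathcal H^n(B_{t_0}(z))\;>\;(1-\delta_0/4)\,\omega_nt_0^n\,, \]
and that hyperbolic balls of radius $t\le2t_0$ have volume at most $(1+\delta_0/4)\,\omega_nt^n$. Take $\rho_z$ sufficiently small compared with $t_0$ and $\delta_0$. By (F2), for large $i$ and all $z'\in B_{6\rho_z}(z_i)$,
\[ \vol B_{t_0+6\rho_z}(z')\;\ge\;\vol B_{t_0}(z_i)\;\ge\;(1-\delta_0/2)\,\omega_n(t_0+6\rho_z)^n\,. \]
The Bishop--Gromov inequality gives $\vol B_t(z')\ge(1-\delta_0)\,\omega_nt^n$ for all $t\le t_0$, as required.

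The balls $B_{\rho_j}(z_j)$ and $B_{\rho_z}(z)$ form an open cover of the compact set $Y$. We select a finite subcover and approximate its centers by points of $B_1(x_i)$. For large $i$, the balls about these points with three times the radius cover $B_1(x_i)$. By Lemma~\ref{reg}, the integral of $|R|^p$ over the balls of the second kind is at most the finite sum $C\sum(3\rho_z)^s$, which does not depend on $i$. The balls of the first kind satisfy (\ref{cover}). Hence $B_1(x_i)$ is $K$-reducible with $K$ independent of $i$. This contradiction proves the claim.

Finally, let $M$ and $x$ be as in the theorem, and let $d(y,x)+2r\le2$. Then $r\le1$, so the metric $r^{-2}g$ again satisfies $\Ric\ge-(n-1)$. In case~(a), the Bishop--Gromov inequality also gives $\vol B_r(y)\ge c(n)\,v\,r^n$. By the claim, all these balls are $K$-reducible for a single constant $K$. Now apply Lemma~\ref{absorb}.
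\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We first show that every sequence as in Lemma~\ref{chart} satisfies
\begin{equation}\label{tozero}
\int_{B_1(x_i)}|R|^p\,d\mu\;\longrightarrow\;0\,.
\end{equation}
It suffices to prove that each subsequence has a further subsequence with this property. So we may assume that there are $\varepsilon_i$-charts with $\varepsilon_i\to0$. Let $D_i$ be the sets given by Lemma~\ref{gram}. By Corollary~\ref{off}, the integral over $B_1(x_i)\setminus D_i$ tends to zero. By (\ref{content}), the radii $r_j$ of the balls forming $D_i$ tend to zero uniformly. For large $i$ we therefore have $\Ric\ge-(n-1)$ on all of $M_i$ after rescaling such a ball to radius one. In view of (\ref{volb}), Theorem~\ref{thm1}(a) applies, and
\[ \int_{D_i}|R|^p\,d\mu\;\le\;C\sum_jr_j^s\;\le\;C\sqrt{\varepsilon_i}\,. \]
This proves (\ref{tozero}). Part~(a) follows by contradiction, using (F3).

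For part~(b), let $(M_i,g_i)$ be closed with $\Ric\ge n-1$ and $\vol M_i\to\vol S^n$. By~\cite{C1}, the $M_i$ converge to the unit sphere in the Gromov--Hausdorff sense. Fix a smooth positive function $f$ on $\R$ which equals $r$ on $[10,30]$ and is locally constant outside a compact set. Consider the complete $(n+1)$-manifolds
\[ N_i\;=\;\big(\R\times M_i,\ dr^2+f(r)^2g_i\big)\,. \]
Their Ricci tensor is diagonal with respect to the product decomposition. For unit vectors $X$ of $g_i$ it is given by
\[ \Ric_{N_i}(\partial_r,\partial_r)=-n\,\frac{f''}f\,,\qquad
\Ric_{N_i}(X,X)=\Ric_{g_i}(X,X)-(n-1)f'^2-ff''\,. \]
So the $N_i$ have a common lower Ricci bound, and $\Ric\ge0$ where $10\le r\le30$.

The distance between two points of $N_i$ is a fixed continuous function of their $r$-coordinates and of the distance between their projections to $M_i$. Hence the $N_i$ converge to the corresponding warped product over $S^n$. In that limit, every ball of radius $5$ centered at $r=20$ is Euclidean. Thus (\ref{tozero}) holds in $N_i$ for any choice of base points with $r=20$.

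By the Bishop--Gromov inequality on $M_i$, a bounded number of unit balls with such centers covers the region $|r-20|\le1/10$. In this region, $|R_{N_i}|=r^{-2}|R_{g_i}-R_1|$. We conclude that $\int_{M_i}|R-R_1|^p\,d\mu\to0$, which proves~(b).
\end{proof}

\section{The Exponent One in the Collapsed Case}\label{sec6}
The following example limits the possible range of Theorem~\ref{thm1}(b). We claim no priority for its conclusion: we recall that collapsing counterexamples to the $L^1$-bound were announced in 2026 by Hao and Zhu and by Cheng, although we have not consulted those papers.

\begin{Prp}
For $n\ge3$ there is no bound for the integral of the scalar curvature over unit balls which holds in all complete $n$-manifolds with $\Ric\ge-(n-1)$.
\end{Prp}
\begin{proof}
Taking products with $\R^{n-3}$, we may assume that $n=3$. Let $t=t(\rho)$ be a smooth positive radial function on $\R^2$, and put $a=t(0)^{-1/2}$. In cylindrical coordinates,
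\[ g\;=\;d\rho^2+t\,\big(a^2\rho^2d\theta^2+dz^2\big) \]
is a smooth metric on $\R^3$. With $\Delta_0=\partial_\rho^2+\rho^{-1}\partial_\rho$, the eigenvalues of its Ricci tensor in the $\rho$-, $\theta$- and $z$-directions are
\[ -\frac{2\Delta_0\sqrt t}{\sqrt t}\,,\qquad -\frac{\Delta_0t}{2t}-\frac{t'}{\rho\,t}\,,\qquad -\frac{\Delta_0t}{2t}\,. \]
For $0<\sigma<1/2$ we choose
\[ t\;=\;1-\tfrac12\,\chi(\rho)\log(\rho^2+\sigma^2)\,, \]
where $\chi\ge0$ is a fixed smooth function which equals one for $\rho\le1/4$ and vanishes for $\rho\ge1/2$. Then $t\ge1$, and $g$ is complete. For $\rho\le1/4$, the function $t$ is decreasing and superharmonic, so $\sqrt t$ is superharmonic too, and $\Ric\ge0$. For $\rho\ge1/4$, the Ricci curvature is bounded independently of $\sigma$.

The diameter of $\Omega=\{\rho\le1/4,\ |z|\le1\}$ is also bounded independently of $\sigma$, because every point of $\Omega$ can be joined radially to the surface $\rho=1/4$. Since $d\mu=a\rho t\,d\rho\,d\theta\,dz$, the scalar curvature $\tau$ satisfies
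\[ \int_\Omega\tau\,d\mu\;\ge\;\int_\Omega\Big(-\frac{t'}{\rho\,t}\Big)\,d\mu\;=\;4\pi\,\frac{t(0)-t(1/4)}{\sqrt{t(0)}}\;\longrightarrow\;\infty\qquad\text{as }\sigma\to0\,. \]
After a fixed rescaling we have $\Ric\ge-2$, and $\Omega$ is covered by a bounded number of unit balls. The negative part of $\tau$ has bounded integral on each of them. Hence the integral of $\tau$ over one of these balls tends to infinity.
\end{proof}

\end{document}
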